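\documentclass{amsart}
\usepackage{amssymb,amsfonts,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Isom}{Isom}

\title[A volume growth gap for virtual abelianness]{On the volume growth of the universal cover of an open manifold with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
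A closed manifold of nonnegative Ricci curvature has a virtually abelian fundamental group, whereas an open one may have any finitely generated nilpotent fundamental group. We show that non-commutativity costs a definite power of volume. There is $\delta(n)>0$ such that, if the universal cover of an open $n$-manifold with $\Ric\ge0$ has volume growth of order greater than $n-\delta(n)$, then every finitely generated subgroup of the fundamental group is virtually abelian. If the cover has Euclidean volume growth with constant $v$, then the whole group has an abelian subgroup whose index is at most polynomial in $1/v$.
\end{abstract}

\maketitle

By the Cheeger--Gromoll splitting theorem \cite{CG}, the fundamental group of a closed manifold with $\Ric\ge0$ is virtually abelian. Much less is true for open (complete and non-compact) manifolds. Finitely generated subgroups of the fundamental group are virtually nilpotent \cite{Mil,Gro}, and all finitely generated virtually nilpotent groups occur \cite{Wei,Wilk}. One would like to know what an open manifold has to pay for a non-abelian nilpotent group. Pan \cite{Pan_esc} showed that it has to pay with a positive escape rate, that is, its shortest geodesic loops must travel a distance from the base point comparable to their lengths. He conjectured there that the escape rate vanishes when the universal cover $\widetilde M$ has Euclidean volume growth. This would make the group virtually abelian.

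In this paper we relate commutativity to volume directly, and we find that there is polynomial room in the relation. The following quantity measures how far $\widetilde M$ is from Euclidean volume growth on the scale of powers of $r$.

\begin{defn}
Let $M$ be an open $n$-manifold of $\Ric\ge0$ and let $\tilde x\in\widetilde M$. The \textit{volume deficit} of $M$ is
$$V(M)=n-\limsup_{r\to\infty}\frac{\log\vol B_r(\tilde x)}{\log r}.$$
\end{defn}

The deficit is nonnegative and does not depend on the base point or on scaling. It vanishes when $\widetilde M$ has Euclidean volume growth. A small deficit, even a zero deficit, still allows every asymptotic cone of $\widetilde M$ to be collapsed. Our main result is a gap theorem.

\begin{thmA}
For each $n$ there is $\delta(n)>0$ such that the following holds. If $M$ is an open $n$-manifold of $\Ric\ge0$ with $V(M)<\delta(n)$, then every finitely generated subgroup of $\pi_1(M)$ is virtually abelian.
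\end{thmA}

There is no assumption on the escape rate, the diameter growth or the asymptotic cones. In large dimensions $\delta(n)$ cannot exceed $2+o(1)$ (see Appendix \ref{app_ex}). Theorem A also shows that Anderson's inequality \cite{An} between the growth of $M$ and the growth of its fundamental group is never close to an equality, unless the group is virtually abelian (see Corollary \ref{cor_anderson}).

Under Euclidean volume growth we can treat the whole group, finitely generated or not, and bound the index. We write $\omega_n$ for the volume of the Euclidean unit ball.

\begin{thmB}
There are $C(n)$ and $N(n)$ such that the following holds. If $M$ is an open $n$-manifold of $\Ric\ge0$ and $\vol B_r(\tilde x)\ge v\,\omega_nr^n$ for all $r>0$, then $\pi_1(M)$ has a normal abelian subgroup of index at most $C(n)v^{-N(n)}$.
\end{thmB}

The same polynomial bound holds in the Cheeger--Gromoll theorem for closed manifolds (see Appendix \ref{app_closed}). In that setting the index cannot be bounded by the dimension alone \cite{BNS_nil}.

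The closest earlier results assume that $\widetilde M$ has Euclidean volume growth and require something more. Pan obtained an abelian subgroup of index at most $C(n,v)$ under a stability condition at infinity \cite{Pan_stable}, and when the escape rate is not $1/2$ \cite{Pan_cone}. Huang and Huang \cite{HH} treated dimension four, and Huang \cite{Hu} treated dimensions five and six. In dimensions up to five these two papers also prove finite generation, as conjectured by Pan and Rong \cite{PR}. In another direction, Navarro, Pan and Zhu \cite{NPZ} proved virtual abelianness for manifolds of sublinear diameter growth in dimensions below $12$. For closed manifolds with non-collapsed covers, see \cite{MRW,SZ}. The index bounds in these works come from compactness arguments, which give no rate in $v$. We do not address finite generation, which fails for general open manifolds with $\Ric\ge0$ \cite{BNS,WY}, and we do not prove that the escape rate vanishes.

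Our approach is to study small isometries at one fixed scale, keeping track of the volume. For an isometry $g$, let $D_g(x)=d(x,gx)$ be its displacement function.

\begin{thm}\label{thm_gleason}
There are $C(n)$ and $N(n)$ such that the following holds. Let $X$ be a complete $n$-manifold of $\Ric\ge0$ with $\vol B_r(p)\ge v\,\omega_nr^n$ for some $p\in X$, $r>0$ and $v\in(0,1]$. Put
$$K=C(n)v^{-N(n)},\qquad \|g\|=\|g\|_r=r^{-1}\sup_{B_r(p)}D_g .$$
Then for all isometries $g,h$ of $X$:
\begin{enumerate}
\item if $w\in B_r(p)$ and $vr\le s\le r$, then $\sup_{B_{2r}(p)}D_g\le K\sup_{B_s(w)}D_g$;
\item if $\|g^j\|\le 1/K$ for $1\le j\le m$, then $\|g\|\le K\|g^m\|/m$;
\item if $\|g\|,\|h\|\le1/K$, then $\|[g,h]\|\le K\|g\|\,\|h\|$;
\item for $0<t\le1$, any family of more than $Kt^{-n^2}$ isometries that move $p$ by at most $r$ has two members $g_1,g_2$ with $\|g_1^{-1}g_2\|\le t$.
\end{enumerate}
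\end{thm}

Properties (2) and (3) are those of a Gleason metric, familiar from Hilbert's fifth problem and approximate groups \cite{BGT,Tao}. Theorem \ref{thm_gleason} is thus a quantitative counterpart of the absence of small subgroups in Ricci limit spaces \cite{CC3,CoN}. A version of that property with unspecified dependence on $v$ is in \cite{PR}. Two features are essential for us. The estimates are linear, however small the isometries are, and the constants are polynomial in $1/v$.

The main step is (1), and its model is a remark about a Killing field $\xi$. The product $\langle\xi,\sigma'\rangle$ is constant along every geodesic $\sigma$. If $E\subset B_r(y)$ has volume $vr^n$, the minimal geodesics from $y$ to $E$ have initial directions of total measure at least $cv$. These directions cannot all be nearly orthogonal to $\xi(y)$, so $|\xi(y)|\le Cv^{-1}\sup_E|\xi|$. An isometry need not come from a Killing field, so we use distance functions from points of $E$ as coordinates instead (Lemma \ref{chart}). They can be linearized only at a polynomially small scale, and only for displacements already known to be small. We supply this a priori smallness by moving along chains of almost Euclidean balls. The chains come from the quantitative stratification of Cheeger and Naber \cite{ChN1}, which we carry out with polynomial dependence on $v$.

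To deduce Theorem A, suppose that $z=[a,b]$ has infinite order and commutes with $a$ and $b$. By (4), some $a^i$ has norm at most a negative power of $r$, up to powers of $K$. Its commutators with $b,b^2,\dots$ form a progression $z^i,z^{2i},\dots$ of about $r$ small elements. By (2), $z^i$ then moves the base point by at most a power of $K$ times a negative power of $r$. Since the group is discrete, $K$ must grow like a power of $r$. Progressions of commutators were used in \cite{Pan_stable,Pan_cone}. The proof of Theorem B follows the Frobenius--Bieberbach proof of Jordan's theorem.

Section \ref{sec_pre} collects the results that we quote. Section \ref{sec_flat} constructs the chains of almost Euclidean balls, and Section \ref{sec_disp} proves Theorem \ref{thm_gleason}(1). Section \ref{sec_small} completes the proofs of Theorem \ref{thm_gleason} and Theorems A and B. Appendix \ref{app_closed} deals with closed manifolds, and Appendix \ref{app_ex} estimates the deficit of some examples.

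\tableofcontents

\section{Preliminaries}\label{sec_pre}

\noindent\textbf{1.1 Volume ratios and flat balls}

Throughout, $X$ is a complete connected $n$-manifold of $\Ric\ge0$, where $n\ge2$, and $0<v\le1$. Unless stated otherwise, $c,C,N$ denote positive constants that depend only on $n$ and may change from line to line. We write $[g,h]=ghg^{-1}h^{-1}$. Displacement functions are $2$-Lipschitz and satisfy
$$D_{gh}\le D_g+D_h,\qquad D_{g^{-1}}=D_g,\qquad D_{hgh^{-1}}=D_g\circ h^{-1}.$$

Let $\theta(x,r)=\vol B_r(x)/(\omega_nr^n)$. By the Bishop--Gromov theorem, $\theta(x,r)$ is at most $1$ and is non-increasing in $r$.

\begin{defn}
A ball $B_s(x)$ is \textit{$\epsilon$-flat} if $\theta(x,s/\epsilon)\ge1-\epsilon$.
\end{defn}

Flatness persists if $s$ is decreased or $\epsilon$ is increased. Comparing $B_{s/\epsilon}(x')$ with $B_{s/\epsilon-Ls}(x)$, we also get, for $(1+nL)\epsilon<1$,
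\begin{equation}\label{nearby}
B_s(x)\text{ is $\epsilon$-flat and }d(x,x')\le Ls\ \Longrightarrow\ B_s(x')\text{ is $(1+nL)\epsilon$-flat}.
\end{equation}

We use freely the Poincar\'e inequalities on balls, the weak type $(1,1)$ maximal inequality, and the Cheng--Yau gradient estimate \cite{CY}. From \cite{CC1} we use cut-off functions with $t|\nabla\phi|+t^2|\Delta\phi|\le C$ at scale $t$, and the segment inequality. The latter states that for $U,U'\subset B_\rho(y)$ and $f\ge0$,
$$\int_{U\times U'}\Big(\int_{\sigma_{xx'}}f\Big)\,dx\,dx'\le C\rho\,(\vol U+\vol U')\int_{B_{2\rho}(y)}f,$$
where $\sigma_{xx'}$ is the minimal geodesic from $x$ to $x'$.\\

\noindent\textbf{1.2 Limit spaces and harmonic maps}

\begin{thm}\label{limits}
Let $(Y,y,\mathfrak m)$ be a pointed measured Gromov--Hausdorff limit of complete $n$-manifolds $(X_i,x_i)$ of $\Ric\ge0$ with renormalized volumes.
\begin{enumerate}
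\item \cite{Co,CC2} $Y=\R^n$ if and only if $\theta(x_i,R)\to1$ for every $R$.
\item \cite{CC1,CC2} $Y=\R^k\times Y'$, where $Y'$ contains no line, and $\mathfrak m$ is the product of Lebesgue measure and a measure on $Y'$.
\item \cite{DG} If $\mathfrak m(B_s(z))/s^n$ does not depend on $s>0$, then $Y$ is a metric cone with vertex $z$.
\item \cite[Theorems 3.1 and 6.2]{CC2} The Hausdorff dimension of $Y$ is at most $n$. If it exceeds $n-1$, then the sequence is non-collapsed, and every tangent cone of $Y$ that splits off $\R^{n-1}$ is $\R^n$.
\end{enumerate}
\end{thm}

For a map $u=(u_1,\dots,u_n)$, put $e(u)=\sum_{i,j}|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|$.

\begin{thm}[\cite{CC1}; see also {\cite[Lemma 1.21]{ChN2}}]\label{harmonic}\
\begin{enumerate}
\item There are $\Lambda(n)\ge10$ and $\eta_0(n)>0$ such that, if $u:B_{\Lambda t}(x)\to\R^n$ is harmonic and $\fint_{B_{\Lambda t}(x)}e(u)\le\eta_0$, then $|u(x)-u(x')|\ge t/2$ whenever $d(x,x')=t$.
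\item For $\eta>0$ there is $\epsilon(n,\eta)>0$ such that, if $B_1(x)$ is $\epsilon$-flat, then there is a harmonic map $u:B_{10}(x)\to\R^n$ with $|\nabla u|\le C$ and $\fint_{B_{10}(x)}e(u)\le\eta$.
\end{enumerate}
\end{thm}

Part (1) is the almost splitting theorem with $n$ directions, where the remaining factor is almost a point for dimension reasons. The gradient and Hessian bounds that are often included in its hypothesis follow, on a smaller ball, from the Bochner formula. Neither theorem assumes a lower volume bound.

\section{Flat balls at a polynomial scale}\label{sec_flat}

In this section we show that two large sets can be joined through flat balls of polynomially small radius. The argument is that of \cite{ChN1}. The point to be checked is that its compactness step needs no lower volume bound.

We say that $x$ is \textit{$\eta$-pinched at scale $t$} if $\theta(x,t/\eta)\ge(1-\eta)\,\theta(x,\eta t)$.

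\begin{lem}\label{pinched}
There is $C_0(n)$ with the following property. For all $\gamma,\epsilon\in(0,1/2)$ there is $\eta(n,\gamma,\epsilon)\in(0,1/5)$ such that, for every ball $B_t(w)\subset X$, the set
$$P=\{x\in B_t(w)\mid x\text{ is $\eta$-pinched at scale $t$ and $B_t(x)$ is not $\epsilon$-flat}\}$$
is covered by at most $C_0\gamma^{2-n}$ balls of radius $\gamma t$.
\end{lem}

\begin{proof}
Suppose that there are counterexamples $P_i\subset B_1(w_i)\subset X_i$ with $\eta_i\to0$. Pass to a limit $(Y,\mathfrak m)$ in which $P_i$ converges to a non-empty compact set $P_\infty$. For $z\in P_\infty$, the ratio $\mathfrak m(B_s(z))/s^n$ does not depend on $s$. Hence $Y$ is a metric cone with vertex $z$.

Write $Y=\R^k\times Y'$ as in Theorem \ref{limits}(2). Two distinct vertices $z,z'$ lie on a line, obtained by dilating about $z'$ the ray from $z$ through $z'$. As $Y'$ contains no line, $P_\infty$ lies in a single slice $\R^k\times\{y'\}$. If $k\le n-2$, then $P_\infty$ is covered by $C_0\gamma^{2-n}$ balls of radius $\gamma/2$. This contradicts the choice of $P_i$ for large $i$.

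Now let $k\ge n-1$. We cannot have $Y=\R^{n-1}$, because then $\mathfrak m$ would be a multiple of Lebesgue measure and balls would grow like $s^{n-1}$. So $Y$ contains the product of $\R^{n-1}$ and a segment, and its dimension is $n$. Since $Y$ is its own tangent cone at $z$, Theorem \ref{limits}(4) gives $Y=\R^n$. By Theorem \ref{limits}(1), the unit balls centered in $P_i$ are $\epsilon$-flat for large $i$, which is again a contradiction.
\end{proof}

\begin{prop}\label{strat}
Let $\theta(y,\rho)\ge v$ and $0<s\le\rho$. The set $S$ of points $x\in B_{2\rho}(y)$ for which $B_s(x)$ is not $\epsilon$-flat satisfies
$$\vol S\le Cv^{-N}(s/\rho)^{3/2}\rho^n,$$
where $C$ and $N$ depend only on $n$ and $\epsilon$.
\end{prop}

\begin{proof}
Let $\rho=1$. Enlarge $C_0$ so that any ball of radius $t$ is covered by $C_0\gamma^{-n}$ balls of radius $\gamma t$, for every $\gamma<1/2$. Fix $\gamma=\gamma(n)<1/2$ with $2C_0\le\gamma^{-1/2}$, and take $\eta$ from Lemma \ref{pinched}.

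Let $x\in B_2(y)$. Since $\theta(x,1/\eta)\ge\eta^nv$, the monotone function $\log\theta(x,\cdot)$ drops by at most $\log(\eta^{-n}v^{-1})$ on $(0,1/\eta]$. If $x$ is not $\eta$-pinched at scale $\gamma^j$, then it drops by at least $\eta$ on $[\eta\gamma^j,\gamma^j/\eta]$. These intervals have bounded overlap. Hence the number of such $j\ge0$ is at most
$$J=C(n,\epsilon)\,(1+\log(1/v)).$$

Choose $l$ with $\gamma^{l+1}<s\le\gamma^l$. Divide $S$ into at most $2^l$ classes according to the set $T\subset\{0,\dots,l-1\}$ of indices $j$ for which the point is not $\eta$-pinched at scale $\gamma^j$. For $x\in S$ and $j<l$, the ball $B_{\gamma^j}(x)$ is not $\epsilon$-flat. So the part of a class that lies in a ball of radius $\gamma^j$ is covered by $C_0\gamma^{2-n}$ balls of radius $\gamma^{j+1}$ if $j\notin T$, and by $C_0\gamma^{-n}$ such balls if $j\in T$. As $|T|\le J$, the set $S$ is covered by at most
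$$C\,2^l(C_0\gamma^{2-n})^l\gamma^{-2J}\le C\gamma^{(3/2-n)l}\gamma^{-2J}$$
balls of radius $\gamma^l$. Each has volume at most $\omega_n\gamma^{nl}$, and $\gamma^{-2J}\le Cv^{-N}$.
\end{proof}

The exponent $3/2$ is useful because it is larger than $1$.

\begin{cor}\label{paths}
For $\epsilon\in(0,1/2)$ there are $c$ and $N$, depending on $n$ and $\epsilon$, such that the following holds. Let $U,U'\subset B_\rho(y)$ have volume at least $v\,\omega_n\rho^n$, and let $s=cv^N\rho$. Then there is a minimal geodesic from a point of $U$ to a point of $U'$ such that $B_s(x)$ is $\epsilon$-flat for every point $x$ on it.
\end{cor}

\begin{proof}
Let $\rho=1$, and let $S$ be the set in Proposition \ref{strat} for $\epsilon/(n+1)$. Consider a minimal geodesic from $U$ to $U'$ of length at least $s$ that passes through a point $x$ with $B_s(x)$ not $\epsilon$-flat. By \eqref{nearby}, it spends length at least $s/2$ in $S$. By the segment inequality, the pairs of endpoints of such geodesics have measure at most $Cs^{-1}\vol S\le Cv^{-N'}s^{1/2}$, with $N'$ from Proposition \ref{strat}. The pairs at distance less than $s$ have measure at most $Cs^n$. For suitable $c$ and $N$, the sum of these bounds is less than $v^2\omega_n^2\le\vol(U\times U')$.
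\end{proof}

Taking $U=U'=B_\rho(y)$, we see in particular that a ball with $\theta(y,\rho)\ge v$ contains the center of an $\epsilon$-flat ball of radius $cv^N\rho$.

\section{Displacement functions and distance coordinates}\label{sec_disp}

We prove Theorem \ref{thm_gleason}(1) in this section. In the first lemma, $\rho$ may be arbitrarily small compared with $R$, and the constants do not depend on their ratio.

\begin{lem}\label{chart}
Let $E\subset B_R(y)\setminus B_{5\rho}(y)$ be measurable with $\vol E\ge vR^n$. Then there are $x_1,\dots,x_n\in E$ and a set $G\subset B_\rho(y)$ with $\vol G\ge\frac12\vol B_\rho(y)$ such that
$$d(w,w')\le Cv^{-1}\max_i|d(x_i,w)-d(x_i,w')|$$
for all $w\in G$ and $w'\in X$ with $d(w,w')\le cv^N\rho$. In particular, for every isometry $g$ and every $w\in G$,
\begin{equation}\label{test}
D_g(w)\le cv^N\rho\ \Longrightarrow\ D_g(w)\le Cv^{-1}\max_iD_g(x_i).
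\end{equation}
\end{lem}

\begin{proof}
The last statement follows from the first, because $d(x_i,gw)=d(g^{-1}x_i,w)$ differs from $d(x_i,w)$ by at most $D_g(x_i)$.

\textbf{Step 1:} choice of the points. Fix $w\in B_{2\rho}(y)$, so that $E\subset B_{2R}(w)$. By Bishop's bound on the Jacobian of $\exp_w$, the points of $E$ that are reached from $w$ by a minimal geodesic with direction in a given set $\Omega$ of unit vectors have volume at most $(2R)^n|\Omega|/n$. Thus, for a uniformly random $x\in E$ and $\alpha>0$, the vector $\nabla d(x,\cdot)$ at $w$ lies within $\alpha v$ of a given linear hyperplane with probability at most $C\alpha$.

Choose $x_1,\dots,x_n\in E$ independently, and put $f_i=d(x_i,\cdot)$. With probability at least $1-C\alpha$, each $\nabla f_i(w)$ has distance at least $\alpha v$ from the span of the others. In that event the Gram matrix satisfies
\begin{equation}\label{gram}
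(\langle\nabla f_i,\nabla f_j\rangle)_{i,j}\ge\kappa I,\qquad\kappa=(\alpha v)^2/n .
\end{equation}
By Fubini's theorem we can fix the $x_i$ so that \eqref{gram} holds on $B_{2\rho}(y)$ outside a set $Z$ of volume at most $C\alpha\vol B_\rho(y)$.

\textbf{Step 2:} choice of $G$. On $B_{4\rho}(y)$ we have $\Delta f_i\le(n-1)/\rho$ in the sense of distributions, so $\Delta f_i$ is a measure there. Testing against a Lipschitz cut-off function shows that $\mu=\sum_i|\Delta f_i|$ satisfies $\mu(B_{3\rho}(y))\le C\rho^{-1}\vol B_\rho(y)$. Let $G$ be the set of $w\in B_\rho(y)$ such that, for all $0<t\le\rho$,
$$\mu(B_t(w))\le\frac{1}{\alpha\rho}\vol B_t(w),\qquad\vol(Z\cap B_t(w))\le\tfrac12\vol B_t(w).$$
By the maximal inequality, $\vol G\ge\frac12\vol B_\rho(y)$ if $\alpha=\alpha(n)$ is small. We fix such an $\alpha$.

\textbf{Step 3:} linearization. Let $w\in G$ and $d=d(w,w')>0$. Put $t=\Lambda d$, with $\Lambda$ from Theorem \ref{harmonic}, and suppose that $\tau=t/\rho\le1/4$. All balls in this step are centered at $w$. Let $h_i$ be the harmonic function on $B_{4t}$ with $f_i-h_i\in W^{1,2}_0(B_{4t})$. By the maximum principle, $|f_i-h_i|\le8t$. Hence
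\begin{equation}\label{energy}
\fint_{B_{4t}}|\nabla(f_i-h_i)|^2=\fint_{B_{4t}}\langle\nabla f_i,\nabla(f_i-h_i)\rangle\le8t\,\frac{\mu(B_{4t})}{\vol B_{4t}}\le C\tau .
\end{equation}
By the gradient estimate, $|\nabla h_i|\le C$ on $B_{3t}$. The Poincar\'e inequality shows that $f_i-h_i$ is within $Ct\tau^{1/2}$ of a constant in the mean square sense. As this function is $C$-Lipschitz on $B_{3t}$, volume comparison gives
\begin{equation}\label{osc}
\operatorname*{osc}_{B_t}\,(f_i-h_i)\le Ct\,\tau^{1/(n+2)} .
\end{equation}
Next, integrate the Bochner inequality $2|\Hess h_i|^2\le\Delta(|\nabla h_i|^2-1)$ against a cut-off function. Since $|\nabla f_i|=1$ almost everywhere, \eqref{energy} gives
$$t^2\fint_{B_t}|\Hess h_i|^2\le C\fint_{B_{2t}}\big||\nabla h_i|^2-1\big|\le C\tau^{1/2}.$$
Let $Q_{ij}$ be the mean of $\langle\nabla h_i,\nabla h_j\rangle$ over $B_t$. By the Poincar\'e inequality and \eqref{energy},
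$$\fint_{B_t}|\langle\nabla h_i,\nabla h_j\rangle-Q_{ij}|+\fint_{B_t}|\langle\nabla f_i,\nabla f_j\rangle-Q_{ij}|\le C\tau^{1/4}.$$

Now assume $\tau\le cv^{n+8}$ with $c$ small. Because \eqref{gram} holds on half of $B_t$, we get $Q\ge\frac12\kappa I$. The harmonic map $u=Q^{-1/2}h$ then satisfies $\fint_{B_t}e(u)\le C\tau^{1/4}/\kappa\le\eta_0$. Theorem \ref{harmonic}(1) gives $|u(w)-u(w')|\ge d/2$, so $|h(w)-h(w')|\ge\kappa^{1/2}d/3$. By \eqref{osc},
$$|f(w)-f(w')|\ge\kappa^{1/2}d/3-Cd\,\tau^{1/(n+2)}\ge\kappa^{1/2}d/4 .$$
Since $\kappa^{1/2}=cv$, this proves the lemma.
\end{proof}

We apply the lemma first inside a flat ball, where $v$ is a dimensional constant.

\begin{lem}\label{local}
There are $\epsilon_0(n)>0$ and $C(n)$ such that the following holds. If $B_s(w)$ is $\epsilon_0$-flat and an isometry $g$ satisfies $D_g\le A$ on a set $E\subset B_s(w)$ with $\vol E\ge\frac12\vol B_s(w)$, then $D_g\le CA$ on $B_{10s}(w)$.
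\end{lem}

\begin{proof}
\textbf{Claim:} for $\beta>0$ there are $\epsilon,\tau>0$, depending on $n$ and $\beta$, such that if $B_\rho(y)$ is $\epsilon$-flat and $D_g\le\tau\rho$ on half of $B_\rho(y)$, then $D_g\le\beta\rho$ on $B_{20\rho}(y)$.

Otherwise, taking $\rho=1$ and passing to a limit, we obtain a nontrivial isometry of $\R^n$ that fixes the limit of sets of volume at least $\omega_n/4$. That limit is not contained in a hyperplane, since otherwise these sets would eventually be covered by $Ca^{1-n}$ balls of radius $a$, for any $a>0$. So the isometry is trivial, and the claim follows.

Let $s=1$ and $y\in B_{10}(w)$. Fix $\rho_0=\rho_0(n)<1$ with $(5\rho_0)^n\le1/8$. The set $E\setminus B_{5\rho_0}(y)$ lies in $B_{11}(y)$ and has volume at least $\omega_n/8$. We apply Lemma \ref{chart} to this set, for each $\rho\le\rho_0$. By \eqref{test}, there are dimensional constants $c_1$ and $C_1\ge1$ such that
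\begin{equation}\label{improve}
D_g\le c_1\rho\text{ on }B_\rho(y)\ \Longrightarrow\ D_g\le C_1A\text{ on half of }B_\rho(y).
\end{equation}
Take $\epsilon$ and $\tau$ from the claim for $\beta=c_1\rho_0/2$, and let $\epsilon_0=\epsilon/(1+10n)$. By \eqref{nearby}, $B_\rho(y)$ is $\epsilon$-flat for all $\rho\le1$.

If $C_1A>\tau\rho_0$, then $D_g(y)\le A+22\le CA$. Otherwise, the claim for $B_1(w)$ shows that \eqref{improve} applies with $\rho=\rho_0$. Suppose that $D_g\le C_1A$ on half of $B_\rho(y)$ and that $C_1A\le\tau\rho$. Then the claim gives $D_g\le c_1\rho/2$ on $B_\rho(y)$, so \eqref{improve} applies with $\rho/2$. We can therefore keep halving $\rho$ until $C_1A>\tau\rho$. At that stage
$$D_g(y)\le C_1A+2\rho\le CA .$$
If $A=0$, the process never stops and gives $D_g(y)=0$.
\end{proof}

Iterating Lemma \ref{local} along a chain of balls would lose a constant factor at each step. We avoid this by restoring the estimate at each step with Lemma \ref{chart}.

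\begin{proof}[Proof of Theorem \ref{thm_gleason}(1)]
We may assume $r=1$ and $s=v$. Put $E=B_v(w)$ and $A=\sup_ED_g$, and fix $y\in B_2(p)$. Every ball of radius at most $10$ with center in $B_{10}(p)$ has $\theta\ge cv$. In particular, $\vol E\ge cv^{n+1}$.

Call $B_L(x)$ \textit{admissible} if it is $\epsilon_0$-flat, $x\in B_{10}(p)$, and $L\le c_2v^2$. Here $c_2(n)$ is chosen so that $\vol B_{5L}(x)\le\frac12\vol E$.

\textbf{Step 1:} there are numbers $A_1=Cv^{-N}A\ge A$ and $a=cv^N$ with the following property. If $B_L(x)$ and $B_L(x')$ are admissible, $d(x,x')\le L$ and $A_1\le aL$, then
$$D_g\le A_1\text{ on }B_L(x)\ \Longrightarrow\ D_g\le A_1\text{ on }B_L(x').$$

Indeed, Lemma \ref{local} gives $D_g\le CA_1\le CaL$ on $B_L(x')$. Apply Lemma \ref{chart} with $\rho=L$ to the set $E\setminus B_{5L}(x')\subset B_{20}(x')$, whose volume is at least $cv^{n+1}$. If $a$ is suitably chosen, \eqref{test} gives $D_g\le Cv^{-n-1}A$ on half of $B_L(x')$. A second use of Lemma \ref{local} gives $D_g\le C'v^{-n-1}A$ on all of $B_L(x')$. The constant $C'\ge1$ does not depend on $A_1$, so we may take $A_1=C'v^{-n-1}A$.

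\textbf{Step 2:} a path from $E$ towards $y$. Let $\rho_j=2^{2-j}$ for $j\ge0$. By Corollary \ref{paths}, there are $\epsilon_0/(n+1)$-flat balls $B_j=B_{L_j}(w_j)$ with $L_j=cv^N\rho_j$ such that
$$B_0\subset E\subset B_{\rho_0}(y),\qquad B_j\subset B_{\rho_j}(y)\ \text{ for }j\ge1 .$$
Here $c$ and $N$ are the same for all $j$. Both $B_j$ and $B_{j+1}$ lie in $B_{\rho_j}(y)$ and have volume at least a fixed power of $v$ times $c\rho_j^n$. We apply Corollary \ref{paths} to these two sets. It gives a geodesic between them along which the balls of radius $s_j$ are $\epsilon_0$-flat, where $s_j=c'v^{N'}\rho_j$. We may arrange that $s_j\le\min\{L_{j+1},c_2v^2\}$. By \eqref{nearby}, the balls of radius $s_j$ centered in $B_j\cup B_{j+1}$ are also $\epsilon_0$-flat. So $w_j$ is joined to $w_{j+1}$ by a path along which all balls of radius $s_j$ are admissible.

\textbf{Step 3:} conclusion. We have $D_g\le A_1$ on $B_{s_0}(w_0)$. Suppose that $D_g\le A_1$ on $B_{s_j}(w_j)$ and $A_1\le as_j$. Then Step 1 carries the bound along the path to $B_{s_j}(w_{j+1})\supset B_{s_{j+1}}(w_{j+1})$. Let $j$ be the first index with $A_1>as_j$. Then
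$$D_g(y)\le D_g(w_j)+2\rho_j\le A_1+Cv^{-N}A_1\le Cv^{-N}A .$$
If $A=0$, there is no such index, and letting $j\to\infty$ gives $D_g(y)=0$.
\end{proof}

\section{Small isometries and virtual abelianness}\label{sec_small}

By Theorem \ref{thm_gleason}(1), an isometry can be measured on a single flat ball at polynomial cost. On that ball we linearize it with harmonic coordinates.

\begin{proof}[Proof of Theorem \ref{thm_gleason}(2)--(4)]
Let $\epsilon\le\epsilon_0$ be a small dimensional constant. By Corollary \ref{paths}, there is an $\epsilon$-flat ball $B_s(w)$ with $w\in B_r(p)$ and $s=cv^Nr\le vr$. Rescale so that $s=1$; then $r=Cv^{-N}\ge1$. Balls without a center are centered at $w$. Put $\nu(g)=\sup_{B_1}D_g$. By (1), used with $s/r$ in place of $v$, there is $K_1=Cv^{-N}$ such that
\begin{equation}\label{equiv}
K_1^{-1}\|g\|\le\nu(g)\le K_1\|g\|\quad\text{for all }g .
\end{equation}
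By Lemma \ref{local}, $D_g\le C\nu(g)$ on $B_{10}$.

Take the harmonic map $u:B_{10}\to\R^n$ of Theorem \ref{harmonic}(2), with $\eta=\eta(n)$ small. By the maximal inequality, there is a set $G\subset B_1$ with $\vol G\ge\frac12\vol B_1$ such that $\fint_{B_t(x)}e(u)\le\eta_0$ for $x\in G$ and $t\le1$. By Theorem \ref{harmonic}(1),
$$|u(x)-u(x')|\ge\tfrac12d(x,x')\quad\text{for }x\in G,\ d(x,x')\le1/\Lambda .$$

If $\nu(g)\le c$, with $c$ small, then $\xi_g=u\circ g-u$ is a harmonic map on $B_9$ with $|\xi_g|\le C\nu(g)$. By the gradient estimate, $|\nabla\xi_g|\le C\nu(g)$ on $B_5$. On $G$ we have $D_g\le2|\xi_g|$, so Lemma \ref{local} gives
\begin{equation}\label{lower}
\nu(g)\le C\sup_{B_1}|\xi_g| .
\end{equation}
The identity $\xi_{gh}=\xi_g\circ h+\xi_h$ and the gradient bound show that, for $\nu(g),\nu(h)\le c/4$,
\begin{equation}\label{cocycle}
|\xi_{gh}-\xi_g-\xi_h|\le C\nu(g)\nu(h)\quad\text{on }B_2 .
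\end{equation}

To prove (2), suppose that $\nu(g^j)\le c'$ for $1\le j\le m$, where $c'\le c/4$. Summing \eqref{cocycle} over the pairs $(g^j,g)$ gives $|\xi_{g^m}-m\xi_g|\le Cc'm\,\nu(g)$ on $B_1$. By \eqref{lower},
$$m\,\nu(g)\le C\nu(g^m)+Cc'm\,\nu(g).$$
For $c'=c'(n)$ small, we get $\nu(g)\le C\nu(g^m)/m$. Now use \eqref{equiv}.

To prove (3), let $\nu(g),\nu(h)\le c/4$. For $x\in B_2$,
$$\xi_{[g,h]}(hgx)=u(ghx)-u(hgx)=\xi_{gh}(x)-\xi_{hg}(x).$$
By \eqref{cocycle}, this has norm at most $C\nu(g)\nu(h)$. Since $hg(B_2)\supset B_1$, \eqref{lower} gives $\nu([g,h])\le C\nu(g)\nu(h)$. Again use \eqref{equiv}.

To prove (4), apply Lemma \ref{chart} to $E=B_{10}\setminus B_5$ with $\rho=1$, and then Lemma \ref{local}. We obtain points $x_1,\dots,x_n\in B_{10}$ and $c_3(n)\in(0,1)$ such that
$$\nu(g)\le c_3\ \Longrightarrow\ \nu(g)\le C_3\max_iD_g(x_i).$$
Let $y_1,\dots,y_l$ be a $c_3/4$-dense subset of $B_1$, with $l\le C$. If $D_g(y_j)\le c_3/2$ for all $j$, then $\nu(g)\le c_3$. An isometry that moves $p$ by at most $r$ sends all these points into $B_{12r}(p)$. For $a\le r$, that ball can be partitioned into at most $(Cr/a)^n$ sets of diameter at most $a$. Record the cell of each $gy_j$ for $a=c_3/2$, and the cell of each $gx_i$ for $a=t/(C_3K_1)$. There are at most $Cv^{-N}t^{-n^2}$ possible records. If $g_1$ and $g_2$ have the same record, then $\nu(g_1^{-1}g_2)\le t/K_1$, and hence $\|g_1^{-1}g_2\|\le t$.

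Each of (1)--(4) remains true when $K$ is increased, so one $K$ serves for all four.
\end{proof}

We can now show that a Heisenberg group of isometries forces polynomial collapse.

\begin{prop}\label{heis}
There is $\delta(n)>0$ with the following property. Let $a,b$ belong to a group of isometries acting properly discontinuously on $X$. Suppose that $z=[a,b]$ has infinite order and commutes with $a$ and $b$. Then for each $p\in X$ there is $C'$ such that
$$\theta(p,r)\le C'r^{-\delta(n)}\quad\text{for all }r\ge1 .$$
\end{prop}

\begin{proof}
Because the action is properly discontinuous and $z$ has infinite order, the numbers
$$\sigma=\inf_{j\ne0}D_{z^j}(p),\qquad\ell=\max\{D_a(p),D_b(p)\}$$
are positive. Let $r\ge\ell$, and let $K=C\theta(p,r)^{-N}\ge1$ be as in Theorem \ref{thm_gleason}. Put
$$m=\lfloor r/\ell\rfloor\ge r/(2\ell),\qquad t=(K/m)^{1/n^2}.$$
We claim that
\begin{equation}\label{tlower}
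t\ge c'K^{-2},\qquad c'=\min\{1/2,\ \sigma/(4\ell)\}.
\end{equation}

We may assume $t\le1/(2K^2)$. The $m+1$ isometries $a^0,\dots,a^m$ move $p$ by at most $r$. By Theorem \ref{thm_gleason}(4), there is $1\le i\le m$ with $\|a^i\|\le t$. For $1\le j\le m$ we have $z^{ij}=[a^i,b^j]=a^i\cdot b^ja^{-i}b^{-j}$. So for $x\in B_r(p)$, Theorem \ref{thm_gleason}(1) gives
$$D_{z^{ij}}(x)\le D_{a^i}(x)+D_{a^i}(b^{-j}x)\le2\sup_{B_{2r}(p)}D_{a^i}\le2Ktr .$$
Thus $\|(z^i)^j\|\le2Kt\le1/K$ for all $j\le m$. By Theorem \ref{thm_gleason}(2),
$$\frac\sigma r\le\|z^i\|\le\frac{2K^2t}{m}\le\frac{4\ell K^2t}{r}.$$
This proves \eqref{tlower}.

By the definition of $t$, \eqref{tlower} implies $K^{2n^2+1}\ge(c')^{n^2}r/(2\ell)$. The proposition follows with $\delta(n)=1/(N(2n^2+1))$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that a finitely generated subgroup of $\pi_1(M)$ is not virtually abelian. By \cite{Mil,Gro}, it has a nilpotent subgroup $H$ of finite index, which we may take to be torsion-free. As $H$ is not abelian, there is $a$ in its second center that is not central. Choose $b\in H$ that does not commute with $a$. Then $[a,b]$ is central in $H$ and has infinite order. Proposition \ref{heis}, applied to $\widetilde M$, gives $\vol B_r(\tilde x)\le C'r^{n-\delta(n)}$ for all $r\ge1$. Hence $V(M)\ge\delta(n)$.
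\end{proof}

Anderson \cite{An} showed that a subgroup of $\pi_1(M)$ with polynomial growth of degree $d$ forces $\vol B_r(x)=O(r^{n-d})$. His counting argument now gives more.

\begin{cor}\label{cor_anderson}
Let $(M,x)$ be an open $n$-manifold of $\Ric\ge0$. Suppose that $\pi_1(M)$ has a finitely generated subgroup of growth degree $d$ that is not virtually abelian. Then $\vol B_r(x)=O(r^{n-d-\delta(n)})$.
\end{cor}

\begin{proof}
For large $r$, at least $c'r^d$ elements of the subgroup move $\tilde x$ by at most $r$, where $c'>0$ does not depend on $r$ \cite{Bass}. Let $F$ be the Dirichlet domain of $\pi_1(M)$ at $\tilde x$. These elements give disjoint translates of $F\cap B_r(\tilde x)$ inside $B_{2r}(\tilde x)$, each of volume $\vol B_r(x)$. By the preceding proof, $\vol B_{2r}(\tilde x)=O(r^{n-\delta(n)})$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\Gamma=\pi_1(M)$ and $p=\tilde x$. Theorem \ref{thm_gleason} holds for all $r$ with the same $K=Cv^{-N}$. Fix a non-principal ultrafilter on the positive integers $r$, and let $\|g\|_\infty$ be the limit of $\|g\|_r$ along it. This function is subadditive and symmetric. It is also invariant under conjugation, since $\|hgh^{-1}\|_r$ and $\|g\|_r$ differ by at most $2D_h(p)/r$. So the subgroup $A$ generated by
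$$S=\{g\in\Gamma\mid\|g\|_\infty<1/(4K)\}$$
is normal.

Consider a finite family of more than $K(8K)^{n^2}$ elements of $\Gamma$. For each large $r$, two of them satisfy $\|g_1^{-1}g_2\|_r\le1/(8K)$, by Theorem \ref{thm_gleason}(4). Some pair does so for a set of $r$ in the ultrafilter, and this pair lies in one coset of $A$. Hence $[\Gamma:A]\le K(8K)^{n^2}$.

It remains to show that any $g,h\in S$ commute. Put $S_1=\{g,h\}$ and
$$S_{k+1}=\{[f,f']\mid f\in S_1,\ f'\in S_k\}.$$
For a set of $r$ in the ultrafilter, $\|g\|_r$ and $\|h\|_r$ are less than $1/(4K)$. For such $r$, Theorem \ref{thm_gleason}(3) gives $\|f\|_r\le4^{-k}/K$ for all $f\in S_k$. The same bound therefore holds for $\|f\|_\infty$. Since $\Gamma$ acts freely and discretely, $S_k=\{e\}$ for large $k$.

Suppose that $g$ and $h$ do not commute. Then the largest $k$ with $S_k\ne\{e\}$ is at least $2$. Choose a nontrivial $z=[f,f']\in S_k$, with $f\in S_1$ and $f'\in S_{k-1}$. It commutes with $g$ and $h$, and so with $f$ and $f'$. By Proposition \ref{heis}, it has finite order $m$. For every $j$,
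$$\|z^j\|_\infty=\|[f^j,f']\|_\infty\le2\|f'\|_\infty\le1/(2K).$$
So there is $r$ with $\|z^j\|_r\le1/K$ for $1\le j\le m$. Theorem \ref{thm_gleason}(2) gives $\|z\|_r\le K\|z^m\|_r/m=0$, a contradiction.
\end{proof}

Our value of $\delta(n)$ is not explicit, because of the compactness argument in Lemma \ref{pinched}. We close the main part of the paper with the resulting question.

\begin{quest}
What is the best constant $\delta(n)$ in Theorem A? Does it stay bounded away from $0$ as $n\to\infty$?
\end{quest}

\appendix

\section{The closed case}\label{app_closed}

The universal cover of a closed manifold of $\Ric\ge0$ splits as $\R^k\times Z$, with $Z$ compact and simply connected \cite{CG}. The proof of Theorem B bounds the index in the Cheeger--Gromoll theorem in terms of the volume of $Z$.

\begin{prop}
Let $M$ be a closed $n$-manifold of $\Ric\ge0$ with $\widetilde M=\R^k\times Z$. If $\vol Z\ge v\,(\diam Z)^{n-k}$, where $0<v\le1$, then $\pi_1(M)$ has a normal abelian subgroup of index at most $C(n)v^{-N(n)}$.
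\end{prop}

\begin{proof}
The group $\Gamma=\pi_1(M)$ lies in $\Isom(\R^k)\times\Isom(Z)$. Its projection to $\Isom(\R^k)$ is crystallographic and has finite kernel $F$. By the theorems of Bieberbach and Minkowski, the elements that project to translations form a normal subgroup $\Gamma_1$ of index at most $C(n)$. If $Z$ is a point, we are done. Otherwise $\dim Z\ge2$, and we apply Theorem \ref{thm_gleason} to $Z$ with $r=2\diam Z$. This gives $K=Cv^{-N}$.

Let $\|g\|$ be the norm of the $Z$-component of $g$. It is invariant under conjugation, since $B_r(p)=Z$, and it is positive on $F\setminus\{e\}$. The set $S=\{g\in\Gamma_1\mid\|g\|<1/(4K)\}$ generates a normal subgroup of $\Gamma$. By Theorem \ref{thm_gleason}(4), its index in $\Gamma_1$ is at most $K(8K)^{n^2}$.

For $g,h\in S$, define $S_l$ as in the proof of Theorem B. Its elements have norm at most $4^{-l}/K$, and they lie in $F$ when $l\ge2$. Hence $S_l=\{e\}$ for large $l$. If $g$ and $h$ do not commute, take a nontrivial $z=[f,f']$ in the last nontrivial $S_l$. It has finite order, and $\|z^j\|=\|[f^j,f']\|\le1/(2K)$ for all $j$. Theorem \ref{thm_gleason}(2) gives $\|z\|=0$, so $z=e$, a contradiction.
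\end{proof}

\section{Examples and their volume deficits}\label{app_ex}

We choose the parameters in Wei's construction \cite{Wei} so as to make the deficit small.

\begin{exmp}
Let $X_1,X_2,X_3$ be a basis of the Heisenberg Lie algebra with $[X_1,X_2]=X_3$, and let $\sigma_1,\sigma_2,\sigma_3$ be the dual left-invariant forms. Let $H$ be the quotient of the Heisenberg group by the integer lattice. On $M=\R^{m+1}\times H$, which has dimension $n=m+4$, consider the metric
$$dr^2+f^2ds_m^2+h^2(\sigma_1^2+\sigma_2^2)+k^2\sigma_3^2 .$$
Here $ds_m^2$ is the unit round metric and, with $q=1+r^2$,
$$f=rq^{-\gamma/2},\qquad h=q^{-\alpha/2},\qquad k=\sqrt\alpha\,q^{-\beta/2},\qquad\beta=1+2\alpha,$$
for $\alpha>0$ and $0<\gamma<1$. Put
$$Q=\frac{m+1+(m-1-m\gamma-2\alpha-\beta)r^2}{q^2}.$$
The Ricci tensor is diagonal. For unit vectors $U$ tangent to the sphere and $e_i$ parallel to $X_i$, its entries are
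\begin{align*}
\Ric(\partial_r,\partial_r)&=\frac{3m\gamma+2\alpha+\beta+\big(m\gamma(1-\gamma)-2\alpha(\alpha+1)-\beta(\beta+1)\big)r^2}{q^2},\\
\Ric(U,U)&=-\frac{f''}f+(m-1)\frac{1-(f')^2}{f^2}-\frac{f'}f\Big(\frac{2h'}h+\frac{k'}k\Big),\\
\Ric(e_1,e_1)&=\Ric(e_2,e_2)=\alpha Q-\frac\alpha{2q},\qquad\Ric(e_3,e_3)=\beta Q+\frac\alpha{2q}.
\end{align*}
The second entry is positive, because $f''/f<0$, $0<f'\le1$, and $h',k'\le0$. Given $\epsilon>0$, choose $\alpha$ so small that $2\alpha(\alpha+1)+\beta(\beta+1)<2+\epsilon/2$, and let $\gamma=(2+\epsilon)/m$. For all large $m$, the first entry is positive and $Q\ge1/q$. Thus $\Ric>0$.

In $\widetilde M$, consider the points with radial coordinate in $[R,2R]$ and Heisenberg coordinate $\exp(aX_1)\exp(bX_2)\exp(cX_3)$, where $|a|,|b|\le R/h(R)$ and $|c|\le R/k(R)$. They lie within distance $6R$ of the origin. For $R\ge1$, their volume is at least a constant times $R\cdot f(R)^m\cdot R^3$, which has order $R^{n-m\gamma}$. So $V(M)\le2+\epsilon$, while $\pi_1(M)$ is the integer Heisenberg group. Consequently, the best constant in Theorem A satisfies $\limsup_{n\to\infty}\delta(n)\le2$.
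\end{exmp}

\end{document}
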